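\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\parag}[1]{\vspace{2mm}\par\noindent{\bf #1} }
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\pts}{\mathcal P}
\newcommand{\lines}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\begin{document}

\title{A structural Szemer\'edi--Trotter Theorem for Integer Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the structural Szemer\'edi--Trotter problem, up to factors of $n^{\eps}$, for points whose coordinates are integers of polynomial size. If $n$ such points and $n$ lines form at least $n^{4/3-\eta}$ incidences, then $n^{1-\eps}$ of the points lie in an affine image of a rectangular grid with at most $n^{1+\eps}$ points. Moreover, the lines include $n^{1/3-\eps}$ families of $n^{2/3-\eps}$ parallel lines. No product structure or additive structure is assumed. The statement is false without a bound on the coordinates.

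We also show that, when $n$ such points span $n^{2-\eta}$ triple lines, $n^{1-\eps}$ of them lie on an irreducible cubic or have a small sum set. The proofs are based on a property of greatest common divisors, which we derive with the determinant method.
\end{abstract}

\section{Introduction}

The Szemer\'edi--Trotter theorem \cite{ST} has been known for over four decades and has several short proofs. None of these proofs explains what a configuration with nearly the maximum number of incidences looks like.

For a set $\pts$ of points and a set $\lines$ of lines in $\RR^2$, let $I(\pts,\lines)$ be the number of pairs $(p,\ell)\in\pts\times\lines$ with $p\in\ell$.

\begin{theorem}\label{th:ST}
{\bf (Szemer\'edi and Trotter)} If $|\pts|=m$ and $|\lines|=n$, then $I(\pts,\lines)=O(m^{2/3}n^{2/3}+m+n)$. Equivalently, for every $j\ge2$, the number of lines that contain at least $j$ points of $\pts$ is $O(m^2/j^3+m/j)$.
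\end{theorem}

The \emph{structural} problem is to describe the configurations of $n$ points and $n$ lines with about $n^{4/3}$ incidences. Sheffer and Silier \cite{SS} obtained such a configuration from an $n^{\alpha}\times n^{1-\alpha}$ section of $\ZZ^2$, for every $1/3\le\alpha\le1/2$. The two endpoints of this family are older constructions of Elekes and of Erd\H os. Sheffer and Silier asked whether the point set must always be a lattice, or at least a Cartesian product of sets with small sum sets. They also asked whether the lines must form about $n^{1/3}$ families of about $n^{2/3}$ parallel lines. Guth and Silier \cite{GS} and Currier \cite{Currier} then found more configurations, with irrational algebraic coordinates.

Most of the known structural results assume that $\pts$ is a Cartesian product. For a real product of size $n^\alpha\times n^{1-\alpha}$ with $1/3<\alpha<1/2$, Sheffer and Silier found many families of concurrent lines or many families of $\Omega(n^{1-2\alpha})$ parallel lines. Dasu, Sheffer, and Shen \cite{DSS} characterized the lines when $\pts$ is a section of the integer lattice. Hanson, Roche-Newton, and Zhelezov \cite{HRZ} improved the incidence bound for products of rational sets with very small product sets. For general point sets, Solymosi \cite{Sol} found small complete subconfigurations, Katz and Silier \cite{KS} studied the cell decompositions, and Currier, Solymosi, and Yu \cite{CSY} proved a form of rigidity. None of these works deduces that the point set is close to a lattice.

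\parag{Our structural results.}
We make this deduction for arbitrary sets of integer points of polynomial size. Such a set may be a very sparse subset of the ambient grid, and may have no two points in the same row or column. An $a\times b$ \emph{grid} is the image of $\{1,\dots,a\}\times\{1,\dots,b\}$ under an invertible affine map.

\begin{theorem}\label{th:main}
For all $C,\eps>0$ there exists $\eta>0$ such that the following holds for every sufficiently large $n$. Let $\pts$ be a set of $n$ points of $\ZZ^2\cap[-n^C,n^C]^2$ and let $\lines$ be a set of $n$ lines, with $I(\pts,\lines)\ge n^{4/3-\eta}$.\\
(a) There exists an $a\times b$ grid $G$ with $a,b\ge n^{1/3-\eps}$ and $ab\le n^{1+\eps}$, such that
\[ |\pts\cap G|\ge n^{1-\eps}\qquad\text{and}\qquad I(\pts\cap G,\lines)\ge n^{4/3-\eps}. \]
(b) The set $\lines$ contains $n^{1/3-\eps}$ families of $n^{2/3-\eps}$ parallel lines, with distinct slopes. Each family is contained in a set of at most $n^{2/3+\eps}$ equally spaced parallel lines.
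\end{theorem}

Thus, in this setting and up to factors of $n^\eps$, the family of Sheffer and Silier is the complete list of extremal point sets, and their questions have positive answers. Theorem \ref{th:main} is also a power saving. A set of integer points of polynomial size that is far from every grid has fewer than $n^{4/3-\eta}$ incidences with every set of $n$ lines. The proof is in Section \ref{sec:main}.

Some bound on the coordinates is necessary. Use the primitive vectors of $\ZZ^3\cap[-r,r]^3$ as homogeneous coordinates of both points and lines, and discard the elements at infinity. This gives $\Theta(r^3)$ points and lines with $\Theta(r^4)$ incidences. A slope $x/y$ in lowest terms belongs to $O(r^2/\max\{|x|,|y|\})$ of the lines, so part (b) fails. After a dilation, the coordinates are integers of size $e^{O(r)}$.

We do not solve the structural problem for arbitrary real points, where this example and those of \cite{Currier,GS} must also be taken into account. Our proof does not provide an explicit value of $\eta$.

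\parag{Greatest common divisors.}
For distinct $p,q\in\ZZ^2$, let $g(p,q)$ be the greatest common divisor of the two coordinates of $p-q$. If $p,q,s$ are collinear, then the ratio between $s-p$ and $q-p$ is $\pm g(p,s)/g(p,q)$. Our main tool, Lemma \ref{le:gcd}, states that $g$ is constant on a large part of every dense graph, unless many edges have both endpoints on one curve of bounded degree. This turns collinearity into a linear equation with fixed coefficients.

The proof of Lemma \ref{le:gcd} uses the determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB}, in a form close to the two-dimensional larger sieve of Helfgott and Venkatesh \cite{HV}. To find dense graphs in a point--line configuration, we follow Solymosi's idea of passing to small cells \cite{Sol}. Our cells are residue classes modulo a prime. This provides about $n^{1/3}$ different cell decompositions, which is enough to pass from local structure to global structure.

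\parag{Additional results.}
For Cartesian products, Theorem \ref{th:main} leads to arithmetic progressions.

\begin{corollary}\label{co:cart}
In the setting of Theorem \ref{th:main}, with $\eta$ sufficiently small, suppose that $\pts=A\times B$. Then an arithmetic progression of length at most $n^{\eps}|A|$ contains at least $n^{-\eps}|A|$ elements of $A$. The same holds for $B$.
\end{corollary}

A \emph{triple line} is a line that contains at least three points of $\pts$. Green and Tao \cite{GT} determined the maximum number of triple lines for large $n$. Elekes and Szab\'o \cite{ES} conjectured that a set with quadratically many triple lines has many points on a possibly degenerate cubic. They proved this for sets on an irreducible curve of bounded degree (see also \cite{RSZ}). For integer points of polynomial size, we obtain the following description without assuming that the points lie on a curve.

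\begin{theorem}\label{th:triple}
For all $C,\eps>0$ there exists $\eta>0$ such that the following holds for every sufficiently large $n$. Let $\pts$ be a set of $n$ points of $\ZZ^2\cap[-n^C,n^C]^2$ that spans at least $n^{2-\eta}$ triple lines. Then there exists $\pts'\subseteq\pts$ with $|\pts'|\ge n^{1-\eps}$ that satisfies at least one of the following:
\begin{itemize}
\item The set $\pts'$ is contained in an irreducible cubic curve.
\item $|\pts'+\pts'|\le n^{1+\eps}$.
\end{itemize}
\end{theorem}

Both cases are needed, as shown by the points $(i,i^3)$ with $|i|\le n/2$ and by a square grid. The proof is in Section \ref{sec:triple}.

\section{Preliminaries}\label{sec:prelim}

\parag{Asymptotic notation.}
If one of our theorems fails, then for some fixed $C$ and $\eps$ there is a sequence of counterexamples with $\eta\to0$ and $n\to\infty$. All of our objects depend on the index of this sequence, and all limits are taken along a fixed non-principal ultrafilter. \emph{Fixed} and \emph{bounded} mean independent of the index. The \emph{exponent} of a quantity $X$ is $\lim\log_n X$. We write $X\la Y$ and $Y\ga X$ when $X\le n^{o(1)}Y$.

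We use three consequences of these conventions.
\begin{itemize}
\item Either $X\ga Y$, or $X\le n^{-c}Y$ for a fixed $c>0$.
\item An estimate that holds for every sequence of choices holds uniformly, since we may make the worst choice at every index.
\item If for every fixed $\delta>0$ an object exists with a loss of $n^{\delta}$, then it exists with a loss of $n^{o(1)}$, by letting $\delta$ tend to zero slowly. In particular, the suprema of exponents that we consider are attained.
\end{itemize}

Consider a bipartite graph with $\la N$ vertices and $\ga N^2$ edges. To \emph{clean} the graph is to repeatedly delete vertices of small degree, so that at least half of the edges remain and all degrees are $\ga N$. We also use the following observation. If the vertices are colored and the two endpoints of every edge have the same color, then one color has $\ga N^2$ edges. Indeed, after cleaning, the color of any vertex has $\ga N$ vertices, each of degree $\ga N$.

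\parag{Divisors.}
A nonzero integer of size $n^{O(1)}$ has at most $\exp(O(\log n/\log\log n))\la1$ divisors \cite[Theorem 317]{HW}. We refer to this as the \emph{divisor bound}. By considering each prime separately, positive integers $m_1,\dots,m_j$ satisfy
\begin{equation}\label{eq:lcm}
\operatorname{lcm}(m_1,\dots,m_j)\ \ge\ \prod_i m_i\Big/\prod_{i<i'}\gcd(m_i,m_{i'}).
\end{equation}

\begin{lemma}\label{le:div} $\qquad$\\
(a) Let $N\ge n^{c}$ for a fixed $c>0$, and let $Q\subset\ZZ^2$ consist of $\la N$ points with coordinates of size $n^{O(1)}$. For $K\la 1$, there are $\la1$ moduli $m$ such that $N/K$ points of $Q$ are congruent to each other modulo $m$.\\
(b) If $1\le q\le n^{O(1)}$, then $\la1$ positive integers of size $n^{O(1)}$ have only prime factors that divide $q$.
\end{lemma}
\begin{proof}
In (a), each such modulus divides $g(p,p')$ for $\ga N^2$ pairs of distinct points of $Q$. By the divisor bound, every pair is counted $\la1$ times.

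For (b), fix $\sigma>0$. The number of such integers up to $Y$ is at most $Y^\sigma\prod(1-\pi^{-\sigma})^{-1}$, where the product is over the primes $\pi$ that divide $q$. There are $o(\log n)$ such primes, so the product is $n^{o(1)}$. It remains to let $\sigma$ tend to zero.
\end{proof}

\parag{Sum sets.}
The following is a version of the Balog--Szemer\'edi--Gowers theorem. It holds in every abelian group.

\begin{theorem}\label{th:BSG}
Let $|A|,|B|\la N$. Let $E\subseteq A\times B$ be a set of $\ga N^2$ pairs whose sums take $\la N$ values. Then there exist $A'\subseteq A$ and $B'\subseteq B$ such that $|E\cap(A'\times B')|\ga N^2$ and each of $A'+B'$, $A'+A'$, and $B'+B'$ has size $\la N$.
\end{theorem}
\begin{proof}
After cleaning $E$, the usual version \cite[Theorem 2.29]{TV} and the Pl\"unnecke--Ruzsa inequalities give $A'\subseteq A$ with $|A'|\ga N$ and $|A'+A'|\la N$. Let $B'$ be the set of elements with $\ga N$ neighbors in $A'$, where the threshold is chosen so that $\ga N^2$ pairs remain. Every translate $b+A'$ with $b\in B'$ contains $\ga N$ of the sums. A maximal family of disjoint translates thus has size $\la 1$. It follows that $B'$ is covered by $\la1$ translates of $A'-A'$, and the Pl\"unnecke--Ruzsa inequalities complete the proof.
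\end{proof}

We also need the asymmetric version of this theorem \cite[Theorem 2.35]{TV}, which in our notation gives the following. Suppose that $|S|\le|A|\le n$ and that $a+s=a'+s'$ has $\ga|A||S|^2$ solutions with $a,a'\in A$ and $s,s'\in S$. Then $\ga|S|$ elements of $S$ lie in a translate of a symmetric set $H$, such that $|H|\la|A|$ and $H+H$ is covered by $\la1$ translates of $H$. We use it in the following form.

\begin{theorem}\label{th:asym}
Under the above assumptions, there exists $S'\subseteq S$ with $|S'|\ga|S|$, such that $|\pm S'\pm\dots\pm S'|\la|A|$ for every bounded number of terms.
\end{theorem}

Finally, suppose that $|A|,|B|\ga N$ and $|A+B|\la N$. By the Cauchy--Schwarz inequality, $a-a'=b'-b$ has $\ga N^3$ solutions. Hence,
\begin{equation}\label{eq:popular}
\ga N\text{ elements have }\ga N\text{ representations both in }A-A\text{ and in }B-B.
\end{equation}

\section{Greatest common divisors}\label{sec:gcd}

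In this section we derive our main tool.

\begin{lemma}\label{le:gcd}
Let $n^c\le N\le n$ for a fixed $c>0$. Let $Q\subset\ZZ^2$ consist of $\la N$ points with coordinates of size $n^{O(1)}$. Let $E\subseteq Q\times Q$ be a set of $\ga N^2$ pairs of distinct points. Then there exists $E'\subseteq E$ with $|E'|\ga N^2$ that satisfies at least one of the following:
\begin{itemize}
\item The function $g$ is constant on $E'$.
\item One irreducible curve of bounded degree contains both points of every pair of $E'$.
\end{itemize}
\end{lemma}
\begin{proof}
Consider the positive integers $d$ that divide $g$ on $\ga N^2$ pairs of $E$, and choose one with the maximum exponent. We keep only these pairs, regard them as a bipartite graph, and clean this graph.

We first record an observation. Suppose that a modulus $m$ is attached to each of $\ga N^2$ edges $(p,q)$, such that $m$ divides $g(p,q)$ and also divides $g(p,q')$ for $\ga N$ neighbors $q'$ of $p$. These neighbors are congruent modulo $m$. By Lemma \ref{le:div}(a) there are $\la1$ possible moduli, so the same modulus is attached to $\ga N^2$ edges. The same holds with the two sides of the graph switched.

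\parag{Many points on a curve.}
Assume that an irreducible curve of bounded degree $D$ contains $\ga N$ vertices of one side, say the second. We keep the $\ga N^2$ edges $(p,q)$ with $q$ on the curve. If at least half of these also have $p$ on the curve, then we are done. Otherwise, we keep the edges with $p$ not on the curve.

By B\'ezout's theorem, the curve is determined by $D^2+1$ of its integer points. By Cramer's rule, it is defined by a polynomial $f$ with integer coefficients of size $n^{O(1)}$. Since $p$ and $q$ are congruent modulo $g(p,q)$ and $f(q)=0$, the number $g(p,q)$ divides the nonzero integer $f(p)$. Thus, $g$ takes $\la1$ values on the edges of each $p$. For at least half of the edges $(p,q)$, the value $g(p,q)$ is then attained on $\ga N$ edges of $p$. The observation, with $m=g(p,q)$, completes this case.

\parag{Few points on every curve.}
We now assume that no curve of bounded degree contains $\ga N$ vertices. If the median of $g/d$ is $\la1$, then we are done by the pigeonhole principle. Otherwise, there is a fixed $\delta>0$ such that $g\ge dn^{\delta}$ on at least half of the edges. We keep these edges and derive a contradiction.

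Let $t$ be a large fixed integer. By H\"older's inequality, there are $\ga N^{2t}$ tuples $(p_1,\dots,p_t,q_1,\dots,q_t)$ in which every $(p_i,q_j)$ is an edge. We fix $2t$ distinct monomials in two variables, each of degree $O(\sqrt t)$. Let $\Delta$ be the determinant of the $2t\times2t$ matrix of the values of these monomials at the points of the tuple.

We discard the tuples with $\Delta=0$. In such a tuple, some row is spanned by the preceding rows. This places the corresponding point on a curve of bounded degree that depends only on the preceding points. Thus, we discard at most $n^{-c'}N^{2t}$ tuples, for a fixed $c'>0$.

We also discard the tuples in which two of the $t^2$ edges $e,e'$ satisfy
\begin{equation}\label{eq:biggcd}
\gcd(g(e),g(e'))\ge dn^{\delta/t^2}.
\end{equation}
We claim that the number of these tuples is not $\ga N^{2t}$. Suppose first that \eqref{eq:biggcd} holds for $\ga N^4$ pairs of edges. Then some $e'$ belongs to $\ga N^2$ of these pairs. By the divisor bound, one divisor of $g(e')$ that is at least $dn^{\delta/t^2}$ divides $g(e)$ for $\ga N^2$ edges $e$. This contradicts the choice of $d$. Next, suppose that \eqref{eq:biggcd} holds for $\ga N^3$ pairs of edges with a common vertex, say $e=(p,q)$ and $e'=(p,q')$. Then $\ga N^2$ edges $e$ belong to $\ga N$ such pairs. For each of these, a divisor $m\ge dn^{\delta/t^2}$ of $g(e)$ divides $g(p,q')$ for $\ga N$ neighbors $q'$. By the observation, this again contradicts the choice of $d$.

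Thus, some tuple is not discarded. The rows of $p_i$ and $q_j$ are congruent modulo $g(p_i,q_j)$, so $g(p_i,q_j)$ divides $\Delta$. Applying \eqref{eq:lcm} to the $t^2$ integers $g(p_i,q_j)/d$ gives
\[ |\Delta|\ \ge\ n^{\delta t^2}\cdot n^{-(t^4/2)(\delta/t^2)}=n^{\delta t^2/2}. \]
On the other hand, the entries of the matrix have size $n^{O(\sqrt t)}$, so $|\Delta|\le n^{O(t^{3/2})}$. This is a contradiction when $t$ is sufficiently large.
\end{proof}

\section{Products with few sums}\label{sec:products}

A small sum set does not suffice for part (a) of Theorem \ref{th:main}, since it allows generalized arithmetic progressions of high dimension. In this section we prove the lemma that rules these out. It relies on the sum-product theorem for an arbitrary modulus \cite[Theorem 1]{Bourgain}. We write $A\bmod m$ for the set of residues of $A$ modulo $m$.

\begin{theorem}\label{th:Bourgain}
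{\bf (Bourgain)} For all $0<\delta_1,\delta_2<1$ there exist $\delta_3,\delta_4>0$ such that the following holds for every sufficiently large integer $q$. Let $A\subseteq\ZZ/q\ZZ$ satisfy $|A|<q^{1-\delta_1}$, and also $|A\bmod m|>m^{\delta_2}$ for every divisor $m>q^{\delta_3}$ of $q$. Then $|A+A|+|AA|>q^{\delta_4}|A|$.
\end{theorem}

In this section and the next, we set $r=n^{1/3}$.

\begin{lemma}\label{le:products}
Let $\Gamma$ and $X$ be sets of $\la r$ nonzero integers of size $n^{O(1)}$, with $|\Gamma+\Gamma|\la r$. Let $E\subseteq\Gamma\times X$ satisfy $|E|\ga r^2$. Assume that the set $Z=\{\gamma x:(\gamma,x)\in E\}$ satisfies $|Z+Z+Z|\la r^2$. Then there exists a positive integer $d$ such that $\ga r^2$ pairs $(\gamma,x)\in E$ satisfy $d\mid\gamma$ and $|\gamma|\la dr$.
\end{lemma}
\begin{proof}
We choose $\ga r^2$ pairs of $E$, a common divisor $d$ of their first coordinates, and a common divisor $d'$ of their second coordinates, so that $dd'$ has the maximum exponent. We keep only these pairs, clean the graph, divide by $d$ and $d'$, and revise $\Gamma,X,Z$ accordingly. Then $|\Gamma|,|X|\ga r$. By the maximality, for every fixed $\delta>0$,
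\begin{equation}\label{eq:nodiv}
\text{no integer }m\ge r^{\delta}\text{ divides }\ga r\text{ elements of }\Gamma\text{ or of }X.
\end{equation}
It suffices to show that the median of $|\gamma|$ over $\Gamma$ is $\la r$. Assume for contradiction that half of the elements of $\Gamma$ satisfy $|\gamma|\ge r^{1+c}$, for a fixed $c>0$.

We fix $C_1\ge1$ such that $\Gamma\subset[-r^{C_1},r^{C_1}]$ and set $\kappa=1/(4C_1)$. Let $\delta_3$ be given by Theorem \ref{th:Bourgain} for $\delta_1=c/(2+2c)$ and $\delta_2=\kappa/2$.

\parag{Choosing a modulus.}
We say that an integer $m\ge r^{\delta_3}$ is \emph{bad} if $|\Gamma\bmod m|<m^\kappa$. We claim that $o(|\Gamma|)$ elements of $\Gamma$ have a bad divisor. Otherwise, $\ga r$ elements have a bad divisor of size $r^{\theta+o(1)}$, for a fixed $\delta_3\le\theta\le C_1$. Set $j=\lfloor C_1/\theta\rfloor+1$, so that $C_1<j\theta\le2C_1$. By \eqref{eq:nodiv} and the divisor bound, we can greedily choose $j$ of these elements whose pairwise greatest common divisors are $\la1$. Let $M$ be the least common multiple of their bad divisors. By \eqref{eq:lcm} we have $M>2r^{C_1}$, so the elements of $\Gamma$ are distinct modulo $M$. However, $|\Gamma\bmod M|\la r^{\kappa j\theta}\le r^{1/2}$. This contradiction proves the claim.

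By the divisor bound, two distinct elements of $\Gamma\cup X$ are congruent modulo $\la1$ elements of $\Gamma$. Thus, for all but $o(|\Gamma|)$ elements $\gamma\in\Gamma$, there are $\la r$ pairs of elements of $\Gamma\cup X$ that are congruent modulo $\gamma$. We choose such an element $\gamma_0$ that has no bad divisor and satisfies $|\gamma_0|\ge r^{1+c}$. Set $q=|\gamma_0|$.

Since $\gamma_0$ has degree $\ga r$, the set $Z$ contains $\ga r$ multiples of $q$. Adding these to one representative of each residue of $Z+Z$ gives distinct elements of $Z+Z+Z$. Hence,
\begin{equation}\label{eq:fewres}
|(Z+Z)\bmod q|\la r.
\end{equation}

\parag{A set with few sums and few products.}
We delete the elements of $\Gamma\cup X$ that are congruent modulo $q$ to more than $K$ others, where $K\la1$ is sufficiently large that half of $E$ remains. Every remaining integer is uniquely the product of an integer coprime to $q$ and a positive integer whose prime factors divide $q$. By Lemma \ref{le:div}(b), we may keep $\ga r^2$ pairs $(\gamma,x)$ for which these second factors have the same values $d_1$ and $d_2$. By \eqref{eq:nodiv}, we have that $d_1,d_2\la1$.

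The residues of $(\gamma/d_1,x/d_2)$ form $\ga r^2$ pairs in the group $(\ZZ/q\ZZ)^*$. Let $Z'$ be the set of products of these pairs. By \eqref{eq:fewres}, the set $Z+Z$ has $\la r$ residues modulo $d_1d_2q$. Thus, $|Z'|\le|Z'+Z'|\la r$. We apply Theorem \ref{th:BSG} in the multiplicative group. In the resulting graph, let $A$ be the set of neighbors of a second coordinate $y$ of maximum degree. Then $|A|\ga r$ and $|AA|\la r$. Since $yA\subseteq Z'$ and $y$ is invertible, we also have that $|A+A|\la r$.

Let $\Gamma'\subseteq\Gamma$ be the set of remaining elements that give rise to $A$, and let $m>q^{\delta_3}$ be a divisor of $q$. Some residue class modulo $m$ contains at least $|\Gamma'|/|A\bmod m|$ elements of $\Gamma'$. By adding these to representatives of the residues of $\Gamma$, we get that
\[ |\Gamma\bmod m|\cdot\frac{|\Gamma'|}{|A\bmod m|}\le|\Gamma+\Gamma|\la r. \]
Since $m$ is not bad, $|A\bmod m|\ga m^\kappa$, and so $|A\bmod m|>m^{\delta_2}$. We also have that $|A|\la r\le q^{1/(1+c)}$, so $|A|<q^{1-\delta_1}$. Theorem \ref{th:Bourgain} now contradicts $|A+A|+|AA|\la|A|$.
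\end{proof}

\section{The main structural result}\label{sec:main}

In this section we prove Theorem \ref{th:main}. We say that $(\pts,\lines)$ is \emph{extremal} if
\begin{itemize}
\item $\pts\subset\ZZ^2\cap[-n^C,n^C]^2$ and $|\pts|,|\lines|\le n=r^3$,
\item $I(\pts,\lines)\ga r^4$,
\item every point and every line is in $\la r$ incidences, and every line is in at least two.
\end{itemize}
By Theorem \ref{th:ST} and its dual, the points and lines with more than $Kr$ incidences account for $O(r^4/K^2+n\log n)$ incidences. Thus, the third property can be achieved by deleting points and lines.

A \emph{collinear pair} is an ordered pair of distinct points of $\pts$ on a line of $\lines$. A \emph{concurrent pair} is an ordered pair of distinct lines of $\lines$ through a point of $\pts$. There are $\la r^5$ pairs of each kind. If a set of points contains $\ga r^5$ collinear pairs, then it has $\ga n$ elements and is in $\ga r^4$ incidences. The same holds for lines and concurrent pairs.

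For every rational direction, we fix one of its two primitive integer vectors. Let $u_\ell$ be the vector of the direction of $\ell\in\lines$. Its coordinates have size $n^{O(1)}$. We write $u\wedge u'$ for the determinant of two vectors.

The proof requires three lemmas. The first turns local agreement into global agreement.

\begin{lemma}\label{le:labels}
Let $(\pts,\lines)$ be extremal. Suppose that every point carries a set of $\la M$ labels, and that in $\ga r^5$ collinear pairs the two points share $\ga M$ labels. Then there are $\ga M$ labels, each shared by $\ga r^5$ collinear pairs. The same holds for lines and concurrent pairs.
\end{lemma}
\begin{proof}
Consider a label that is carried by $m$ points, and let $j\ge1$. Lines with at most $j$ of these points contain $\la jmr$ pairs of them. By Theorem \ref{th:ST} and a dyadic sum, the other lines of $\lines$ contain $\la m^2/j+mr$ pairs. Setting $j=1+(m/r)^{1/2}$, the number of collinear pairs that share the label is
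\[ \la m^{3/2}r^{1/2}+mr=mr^2\left((m/n)^{1/2}+1/r\right). \]
The sum of $m$ over all labels is $\la Mn$. Thus, the labels with $m\le n/K$ contribute $\la Mr^5(K^{-1/2}+1/r)$ to a total of $\ga Mr^5$. For a suitable $K\la1$, this is at most half of the total. There are $\la M$ other labels and each contributes $\la r^5$, which implies the claim. The proof for lines is dual.
\end{proof}

We set $L=\exp(\log n/\sqrt{\log\log n})$. Then $L\la1$, while $L/2$ exceeds the number of divisors of any nonzero integer of size $n^{O(1)}$.

\begin{lemma}\label{le:cells}
Let $(\pts,\lines)$ be extremal. Then there exists a family of $\ga r^3$ subsets of $\pts$, called \emph{cells}, with the following properties. Every cell has $\la r$ points, and $\ga r^2$ lines of $\lines$ contain at least $L$ of these points. Every point is in at most $r$ cells, and every two distinct points are together in $O(1)$ cells.
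\end{lemma}
\begin{proof}
We may assume that every line contains at least $r/K$ points, where $1\le K\la1$. Consider the primes $\pi$ between $r/(4KL)$ and $r/(2KL)$. There are $\ga r$ such primes, and a nonzero integer of size $n^{O(1)}$ is divisible by $O(1)$ of them. Our cells are intersections of $\pts$ with residue classes of $\ZZ^2$ modulo these primes. This ensures the last sentence of the lemma.

By averaging, at least half of the primes $\pi$ have the following two properties: There are $\la r^4$ collinear pairs that are congruent modulo $\pi$, and there are $\la r^4$ concurrent pairs $(\ell,\ell')$ with $\pi\mid u_\ell\wedge u_{\ell'}$. We fix such a prime and find $\ga r^2$ cells modulo $\pi$.

Two incidences \emph{conflict} if they have the same line and congruent points, or the same point and lines that are parallel modulo $\pi$. There are $\la r^4$ conflicts. The integer points of a line occupy $\pi$ residue classes. Thus, for at least half of the incidences $(p,\ell)$, the class of $p$ contains at least $L$ points of $\pts\cap\ell$. By Tur\'an's theorem, there is a set $J$ of $\ga r^4$ such incidences with no conflicts.

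We claim that any $\ga r^4$ incidences of $J$ involve $\ga r^2$ classes. Indeed, after repeatedly deleting points and lines of small degree, every remaining point and line is in $\ga r$ of these incidences. The lines through one remaining point have $\ga r$ distinct directions modulo $\pi$, and each of them meets $\ga r$ classes. Two such lines have only one class in common, which proves the claim.

Let $m$ be the median, over $(p,\ell)\in J$, of the number of points of $\pts$ in the class of $p$. At most $n/m$ classes have at least $m$ points, so the claim implies that $m\la r$. Thus, half of $J$ lies in classes with $\la r$ points. Each of these classes has $\la r^2$ incidences, and there are at most $r^2$ classes. We conclude that $\ga r^2$ of them contain $\ga r^2$ incidences of $J$. Within one class, these incidences have distinct lines.
\end{proof}

\begin{lemma}\label{le:triples}
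Let $(\pts,\lines)$ be extremal. Then there exist a rational $\mu\notin\{0,1\}$ and $\ga r^3$ cells with the following property. For each such cell $Q$ there is an integer $g_Q\neq0$, such that $\ga r^2$ lines $\ell\in\lines$ contain a triple $p,q,s\in Q$ with
\[ q-p=g_Qu_\ell\qquad\text{and}\qquad s=(1-\mu)p+\mu q. \]
\end{lemma}
\begin{proof}
Consider a cell $Q$ from Lemma \ref{le:cells}. An irreducible curve is \emph{big} if its degree is at most $\log n$ and it contains at least $r^{0.9}$ points of $Q$. Two such curves have at most $\log^2n$ common points. Thus, there are $\la r^{0.1}$ big curves, and $\la r^{0.2}$ points lie on more than one of them. We discard the lines that are big or that contain such a point of $Q$. This removes $\la r^{1.2}$ lines.

Let $\ell$ be one of the $\ga r^2$ remaining lines with at least $L$ points of $Q$. Choose $p\in\ell\cap Q$. At least $L/2$ other points $q\in\ell\cap Q$ do not lie on a big curve together with $p$. We call these points \emph{candidates} and write $q-p=t_qu_\ell$. When we apply Lemma \ref{le:gcd} with $N=r$ to pairs of a point $p$ and a candidate, the second case cannot occur.

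Fix $\delta>0$. We successively choose candidates $q_1,q_2,\dots$, each increasing $\operatorname{lcm}(t_{q_1},t_{q_2},\dots)$ by a factor of at least $n^\delta$. We say that $\ell$ \emph{overflows} if the least common multiple exceeds $2n^C$, and then we stop. The number of steps is bounded.

Suppose that $\ga r^2$ lines overflow. We may assume that they all do so after $j$ steps. By applying Lemma \ref{le:gcd} to the pairs $(p,q_i)$ for each $1\le i\le j$, we keep $\ga r^2$ lines on which each $|t_{q_i}|=g(p,q_i)$ has a constant value $m_i$. The points $p$ and $q_i$ are congruent modulo $m_i$. By the coloring observation of Section \ref{sec:prelim}, we may keep $\ga r^2$ lines for which the residue of $p$ modulo every $m_i$ is constant. Since $\operatorname{lcm}(m_1,\dots,m_j)>2n^C$, all these lines have the same point $p$. This is impossible, since $p$ is on $\la r$ lines.

Thus, at least half of the lines do not overflow. For such a line, let $m\le2n^C$ be the final least common multiple. Every candidate satisfies $|t_q|<n^\delta\gcd(t_q,m)$. There are more candidates than divisors of $m$, so two candidates $q,s$ have the same greatest common divisor with $m$. Then $s=(1-\mu)p+\mu q$, where $\mu=t_s/t_q$ is a ratio of two integers of size less than $n^\delta$.

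We let $\delta$ tend to zero, so that there are $\la1$ possible values of $\mu$. One value is then attained by $\ga r^2$ lines in each of $\ga r^3$ cells. In each of these cells, we apply Lemma \ref{le:gcd} to the pairs $(p,q)$ and fix the sign of $t_q$.
\end{proof}

We choose one such triple for every line of every such cell, and refer to $(p,q)$ as a \emph{marked pair} of the cell. Two points are together in $O(1)$ cells. Thus, keeping $\ga r^2$ marked pairs from each cell leaves $\ga r^5$ distinct collinear pairs.

We restate Theorem \ref{th:main} in the notation of Section \ref{sec:prelim}, and then prove it.
\vspace{2mm}

\noindent{\bf Theorem \ref{th:main}.}
\emph{Let $(\pts,\lines)$ be extremal.\\
(a) There exists an $a\times b$ grid $G$ with $a,b\ga r$ and $ab\la n$, such that $|\pts\cap G|\ga n$ and $I(\pts\cap G,\lines)\ga r^4$.\\
(b) The set $\lines$ contains $\ga r$ families of $\ga r^2$ parallel lines, with distinct slopes. Each family is contained in a set of $\la r^2$ equally spaced parallel lines.}

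\begin{proof}
We first show that there are few directions, then that there are few differences along the lines, and finally that both come from a lattice.

\parag{Differences of directions.}
For $x\in\pts$, let $D_x$ be the set of the vectors $u_\ell$ of the lines through $x$. Then $|D_x|\la r$. Consider a cell $Q$ from Lemma \ref{le:triples}. Its marked pairs satisfy $(1-\mu)p+\mu q\in Q$. By Theorem \ref{th:BSG}, we may keep $\ga r^2$ of these pairs, whose first and second points lie in sets $Q_1$ and $Q_2$ with $|(1-\mu)Q_1+\mu Q_2|\la r$. We clean the graph of these pairs.

Let $(p,q)$ be a remaining pair. The neighbors of $p$ form a set $p+g_QD_p'\subseteq Q_2$, and the neighbors of $q$ form a set $q-g_QD_q'\subseteq Q_1$. Here $D_p'\subseteq D_p$ and $D_q'\subseteq D_q$ have size $\ga r$. It follows that $|\mu D'_p-(1-\mu)D'_q|\la r$.

We label every $x\in\pts$ with the vectors that have at least $r/K$ representations in $\mu D_x-\mu D_x$ or in $(1-\mu)D_x-(1-\mu)D_x$, for a sufficiently large $K\la1$. Every point has $\la r$ labels. By \eqref{eq:popular}, the above points $p$ and $q$ share $\ga r$ labels. By Lemma \ref{le:labels}, there are $\ga r$ labels that are each carried by $\ga n$ points. After dividing by $\mu$ or by $1-\mu$, we obtain a set $W$ of $\ga r$ nonzero vectors such that
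\begin{equation}\label{eq:W}
\text{each }w\in W\text{ has }\ga r\text{ representations in }D_x-D_x\text{, for }\ga n\text{ points }x.
\end{equation}
A point $x$ serves $\la r$ vectors in \eqref{eq:W}, so $|W|\la r$. Some point $x$ serves $\ga r$ vectors, so $\ga r^2$ pairs of $D_x\times W$ have their sum in $D_x$. Theorem \ref{th:BSG} gives $U\subseteq W$ with $|U|\ga r$ and $|U+U|\la r$.

\parag{Few directions.}
By \eqref{eq:W}, there are $\ga nr^2=r^5$ concurrent pairs $(\ell,\ell')$ with $u_\ell-u_{\ell'}\in U$. We label each line $\ell$ with the $\la r$ elements of $(u_\ell+U)\cup(u_\ell+U+U)$. The two lines of such a pair share the labels $u_\ell+U$. By Lemma \ref{le:labels}, some label $z$ is shared by $\ga r^5$ concurrent pairs. We delete the lines that do not carry $z$. The configuration is still extremal, and all vectors $u_\ell$ lie in $(z-U)\cup(z-U-U)$. Thus, the set $D=\{u_\ell:\ell\in\lines\}$ now satisfies $|D|\la r$.

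\parag{Few differences along the lines.}
We apply Lemma \ref{le:triples} to the new configuration. For each line $\ell$, we choose an integer point $p_\ell\in\ell$ and set $A_\ell=\{t\in\ZZ:p_\ell+tu_\ell\in\pts\}$. There are $\ga n$ lines that each contain $\ga r^2$ marked pairs. On each of them, we apply Theorem \ref{th:BSG} to the relation $(1-\mu)p+\mu q\in\pts\cap\ell$. This leaves $\ga r^5$ marked pairs, such that the second points of the pairs on any one line have a sum set of size $\la r$.

For $p\in\pts$, we join a line $\ell$ through $p$ to an integer $t$ when $(p,p+tu_\ell)$ is a remaining marked pair. Such a $t$ equals $g_Q$ for one of the at most $r$ cells that contain $p$. Thus, this bipartite graph has $\la r$ vertices. For $\ga n$ points $p$, it has $\ga r^2$ edges. By the Cauchy--Schwarz inequality, there are $\ga r^5$ concurrent pairs $(\ell,\ell')$ with a set $T$ of $\ga r$ common neighbors. Such a set satisfies $|T+T|\la r$, and both $A_\ell$ and $A_{\ell'}$ contain translates of it.

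We label $\ell$ with the integers that have at least $r/K$ representations in $A_\ell-A_\ell$, for a sufficiently large $K\la1$. Every line has $\la r$ labels, and by \eqref{eq:popular} the above pairs share $\ga r$ labels. By Lemma \ref{le:labels}, there are $\ga r$ nonzero labels that are each carried by $\ga n$ lines. As in the passage from $W$ to $U$, we find a set $\Gamma$ of $\ga r$ such labels with $|\Gamma+\Gamma|\la r$.

For every $\gamma\in\Gamma$, there are $\ga r^4$ collinear pairs whose difference is in $\gamma D$. A vector is the difference of at most $n$ pairs, and $|D|\la r$. Hence, there exists a set $S\subseteq\{\gamma u:\gamma\in\Gamma,\ u\in D\}$ with $|S|\ga r^2$, such that
\begin{equation}\label{eq:S}
\text{every vector of }S\text{ is the difference of }\ga n\text{ collinear pairs.}
\end{equation}
The vector $\gamma u$ determines both $\gamma$ and $u$, so we may regard $S$ as a bipartite graph between $\Gamma$ and $D$.

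By \eqref{eq:S}, there are $\ga n|S|$ pairs of $\pts\times S$ whose sum is in $\pts$. By the Cauchy--Schwarz inequality, Theorem \ref{th:asym} applies to $\pts$ and $S$. After passing to a subset of $S$ of size $\ga r^2$, we may assume that
\begin{equation}\label{eq:sums}
|\pm S\pm\dots\pm S|\la n\quad\text{for every bounded number of terms.}
\end{equation}

\parag{The differences are dense in a progression.}
We clean $S$ and remove the deleted vertices from $D$. Then $|D|\ga r$, and every $u\in D$ has $\ga r$ multiples in $S$. For distinct $u,u'\in D$, at most one $u_0\in D$ satisfies $u_0\wedge u=u_0\wedge u'$. By averaging and the Cauchy--Schwarz inequality, there exists $u_0\in D$ for which $u_0\wedge u$ takes at least $|D|/2$ values. Let $X$ be the set of nonzero values, and choose one $u\in D$ for each. The vectors $\gamma u\in S$ with these $u$ give a set $E\subseteq\Gamma\times X$ of $\ga r^2$ pairs $(\gamma,u_0\wedge u)$.

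The set $Z$ of products of these pairs is contained in $u_0\wedge S$. For every element of $Z+Z+Z$, choose a preimage in $S+S+S$ and add to it the $\ga r$ multiples of $u_0$ in $S$. The resulting vectors are distinct, so \eqref{eq:sums} implies that $|Z+Z+Z|\la r^2$.

We apply Lemma \ref{le:products}, keep the corresponding $\ga r^2$ vectors of $S$, and clean again. Every vector of $S$ now has the form $dtu$, where $u\in D$ and $t$ is an integer with $|t|\le R$. Here $d$ does not depend on the vector, and $r\le R\la r$. We still have that $|D|\ga r$ and that every $u\in D$ has $\ga r$ multiples in $S$.

Let $R'\la r$. By Ruzsa's covering lemma \cite[Lemma 2.14]{TV}, for every $u\in D$, the progression $\{dtu:|t|\le R'\}$ is covered by $\la1$ translates of $S-S$. By \eqref{eq:sums}, for every bounded number of vectors $v_1,\dots,v_j\in D$, we get that
\begin{equation}\label{eq:gap}
\left|\left\{t_1v_1+\dots+t_jv_j\ :\ t_i\in\ZZ,\ |t_i|\le R'\right\}\right|\la n.
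\end{equation}

\parag{The directions are dense in a lattice.}
Choose $u_1,u_2\in D$ that maximize $|u_1\wedge u_2|$, and let $\Lambda$ be the lattice that they generate. In the basis $u_1,u_2$, the coordinates of every vector of $D$ lie in $[-1,1]$. By including $u_1$ and $u_2$ in \eqref{eq:gap}, with coefficients up to $r$, we see that
\begin{equation}\label{eq:classes}
\text{every set as in \eqref{eq:gap} meets }\la r\text{ cosets of }\Lambda.
\end{equation}

We claim that every $u\in D$ has order $\la r$ in $\ZZ^2/\Lambda$. Suppose that this fails for $u$, and consider any $u'\in D$. By \eqref{eq:classes} and the pigeonhole principle, the lattice $\{(x,y)\in\ZZ^2:xu+yu'\in\Lambda\}$ has $\ga r$ points in $[-r,r]^2$. If these points span the plane, then this lattice has index $\la r$ in $\ZZ^2$, contrary to the assumption on $u$. Thus, they lie on a line through the origin, and the lattice contains a nonzero point with $|x|,|y|\la1$. By the assumption on $u$, we have that $y\ne0$. The coordinates of $xu+yu'$ in the basis $u_1,u_2$ are integers of size $\la1$. This leaves $\la1$ possibilities for $u'$, which contradicts $|D|\ga r$.

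By the claim and \eqref{eq:classes}, adjoining a bounded number of vectors of $D$ to $\Lambda$ gives a lattice in which $\Lambda$ has index $\la r$. We now use a greedy argument, in the style of the inverse Littlewood--Offord theorems of Tao and Vu \cite{TVLO}. Fix $\delta>0$. As long as some vector of $D$ multiplies the index by more than $r^\delta$, we adjoin it. This process ends after $O(1/\delta)$ steps, with a lattice $\Lambda'$. Every $u\in D$ then satisfies $tu\in\Lambda'$ for an integer $1\le t\le r^\delta$. For the most common $t$, the lattice $t^{-1}\Lambda'$ contains at least $r^{-\delta}|D|$ vectors of $D$, and contains $\Lambda$ with index $\la r^{1+2\delta}$. Letting $\delta$ tend to zero, we obtain a lattice $\Lambda^*$ that contains $\Lambda$ with index $\la r$ and contains $\ga r$ vectors of $D$.

\parag{The grid.}
The set
\[ B_0=d\cdot\left(\Lambda^*\cap\{xu_1+yu_2\ :\ x,y\in[-R,R]\}\right) \]
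has $\la R^2r\la n$ points and contains $\ga r^2$ vectors of $S$. By the discrete John theorem \cite[Lemma 3.36]{TV}, it is contained in a set
\[ B=\{xw_1+yw_2\ :\ x,y\in\ZZ,\ |x|\le a_0,\ |y|\le b_0\}, \]
where $w_1,w_2$ are linearly independent and $|B|=O(|B_0|)$.

We label every $p\in\pts$ with the elements of $p+B+B$. By \eqref{eq:S}, there are $\ga r^5$ collinear pairs whose difference is in $B$, and the two points of each share at least $|B|$ labels. By Lemma \ref{le:labels}, some translate $G$ of $B+B$ contains $\ga r^5$ collinear pairs. Then $G$ is an $a\times b$ grid with $ab\la n$, $|\pts\cap G|\ga n$, and $I(\pts\cap G,\lines)\ga r^4$.

There are $\la r$ directions, and the lines of one direction have at most $n$ incidences. Thus, each of $\ga r$ directions has $\ga r^2$ lines that contain $\ga r$ points of $\pts\cap G$. Write such a direction as $xw_1+yw_2$ with coprime integers $x,y$, and ignore the two directions with $xy=0$. A line in this direction contains $\ga r$ points of $G$, so $1\le|x|\la a/r$ and $1\le|y|\la b/r$. In particular, $a,b\ga r$, which completes the proof of part (a). The lines in this direction that meet $G$ belong to a set of at most $|y|a+|x|b\la r^2$ equally spaced parallel lines. This proves part (b).
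\end{proof}

\begin{proof}[Proof of Corollary \ref{co:cart}]
Let $G$ be the grid from Theorem \ref{th:main}. Since $|\pts\cap G|\ga|A||B|$, some horizontal line contains $\ga|A|$ points of $\pts\cap G$ and some vertical line contains $\ga|B|$ such points. These two lines intersect $G$ in arithmetic progressions, of lengths $\lambda_1\ga|A|$ and $\lambda_2\ga|B|$. The sum of the two progressions consists of $\lambda_1\lambda_2$ points of $G+G$. Thus, $\lambda_1\lambda_2\la|A||B|$, so $\lambda_1\la|A|$ and $\lambda_2\la|B|$.
\end{proof}

\section{Elekes and Szab\'o's structural problem}\label{sec:triple}

We end with the proof of Theorem \ref{th:triple}, which is a short consequence of Lemma \ref{le:gcd}. We rely on the following result from \cite{RSZ}.

\begin{theorem}\label{th:RSZ}
{\bf (Raz, Sharir, and de Zeeuw)} Consider $n$ points on an irreducible curve of bounded degree that is neither a line nor a cubic. These points determine $O(n^{11/6})$ collinear triples of distinct points.
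\end{theorem}

In the notation of Section \ref{sec:prelim}, we need to prove the following.
\vspace{2mm}

\noindent{\bf Theorem \ref{th:triple}.}
\emph{Let $\pts$ be a set of $n$ points of $\ZZ^2\cap[-n^C,n^C]^2$ that spans $\ga n^2$ triple lines. Then there exists $\pts'\subseteq\pts$ with $|\pts'|\ga n$ that is contained in an irreducible cubic or satisfies $|\pts'+\pts'|\la n$.}

\begin{proof}
We choose an ordered triple $(p,q,s)$ of distinct points of $\pts$ on every triple line. Any two points of a triple determine it. We apply Lemma \ref{le:gcd} to the pairs $(p,q)$, then to the pairs $(p,s)$ of the remaining triples, and then to the pairs $(q,s)$. This leaves $\ga n^2$ triples. Each of the three positions takes $\ga n$ values on these triples.

Suppose that at least two of the three applications gave a curve. These two curves have $\ga n$ common points, so they are identical. This curve contains all of the remaining triples. It is not a line, since the triples lie on distinct lines. By Theorem \ref{th:RSZ}, it is a cubic.

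Otherwise, after renaming the positions, both $g(p,q)$ and $g(p,s)$ are constant. The vectors $(q-p)/g(p,q)$ and $(s-p)/g(p,s)$ are parallel and primitive, so they are equal up to sign. Thus, there exists a rational $\mu\notin\{0,1\}$ such that $(1-\mu)p+\mu q\in\pts$ for $\ga n^2$ pairs $(p,q)$. By applying Theorem \ref{th:BSG} to $(1-\mu)\pts$ and $\mu\pts$, we obtain $\pts'\subseteq\pts$ with $|\pts'|\ga n$ and $|\pts'+\pts'|\la n$.
\end{proof}

\end{document}
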